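# The minimal number of fixed points of a Hamiltonian diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least number of fixed points of a nondegenerate Hamiltonian diffeomorphism for two large classes of closed symplectic manifolds of dimension at least six. On every symplectically aspherical manifold it is the stable Morse number. On every simply connected manifold with $b_2\ge3$ it is the integral Floer bound of Bai and Xu, for an open dense set of symplectic forms. Both results come from a surgery procedure for fixed point sets. The same procedure gives a smooth Hamiltonian diffeomorphism of a closed four-manifold with a single fixed point.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $d=2n$. We use the following invariants.

- $\operatorname{Arn}(M,\omega)$ is the least number of fixed points of a Hamiltonian diffeomorphism whose fixed points are all nondegenerate.
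- $\operatorname{Mor}(M)$ is the least number of critical points of a Morse function on $M$.
- The *stable Morse number* $\operatorname{SM}(M)$ is the same minimum for Morse functions on the spaces $M\times\mathbb R^k$ that equal a nondegenerate quadratic form on $\mathbb R^k$ outside a compact set.
- The minimal Chern number $N\ge0$ is defined by $c_1(\pi_2M)=N\mathbb Z$.
- For $i\in\mathbb Z/2N$, let $\tau_i$ be the least number of generators of $\bigoplus_{k\equiv i}\operatorname{Tors}H_k(M;\mathbb Z)$, and put
$$\operatorname{BX}(M,\omega)=\operatorname{rank}H_*(M;\mathbb Z)+2\sum_{i\in\mathbb Z/2N}\tau_i .$$

The flow of a small Morse function gives $\operatorname{Arn}\le\operatorname{Mor}$. The Morse-number form of Arnold's conjecture [1] asserts equality.

### Previous results

The bound $\operatorname{Arn}\ge\operatorname{rank}H_*(M)$ is due to Floer [11] in the monotone case and to Fukaya–Ono [12] and Liu–Tian [19] in general. Fukaya, Oh, Ohta and Ono [13] give detailed foundations for the Floer complex behind it. Abouzaid–Blumberg [2] extended the bound to finite fields. We shall use the following two stronger lower bounds.

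* **Bai–Xu** [4, Theorem A]: $\operatorname{Arn}\ge\operatorname{BX}$ for every $(M,\omega)$.
* **Dimitroglou Rizell–Golovko** [9], and independently Pöder: $\operatorname{Arn}\ge\operatorname{SM}$ if $M$ is *symplectically aspherical*, meaning that $\omega$ and $c_1$ vanish on $\pi_2M$.

To our knowledge, $\operatorname{Mor}$ has been the only general upper bound. Recent preprints of OpenAI [20] construct special manifolds where it is not attained. There are examples with $\operatorname{Arn}<\operatorname{Mor}$ in dimension 12, simply connected examples with $\operatorname{Arn}<\operatorname{SM}$ in dimension 22, and an example with $\operatorname{Arn}=\operatorname{BX}<\operatorname{SM}$ in dimension 3332.

The degenerate form of the conjecture also fails [20], and Jiao [15] found a map of $S^2\times S^2$ with two fixed points. For $d\ge6$, Jiao and Yuan [16] showed that, under a small-period hypothesis, the minimum over all Hamiltonian diffeomorphisms is one or two.

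### New results

**Theorem A.** *If $d\ge6$, then $\operatorname{Arn}(M,\omega)\le\operatorname{SM}(M)$. Consequently every symplectically aspherical manifold of dimension at least six satisfies*
$$\operatorname{Arn}(M,\omega)=\operatorname{SM}(M).$$

Say that $\omega$ has *dense periods* if $\{\omega(A): A\in\pi_2M,\ c_1(A)=0\}$ is dense in $\mathbb R$.

**Theorem B.** *Let $M$ be simply connected with $d\ge6$. If $\omega$ has dense periods, then*
$$\operatorname{Arn}(M,\omega)=\operatorname{BX}(M,\omega).$$
*If $b_2(M)\ge3$, this equality holds on a $C^\infty$-open and dense subset of the space of symplectic forms on $M$.*

So in both classes the Floer complex is the only obstruction to removing nondegenerate fixed points.

**Corollary C.**

1. *In every even dimension $d\ge6$ there are symplectically aspherical projective manifolds on which $\operatorname{Mor}-\operatorname{Arn}$ is arbitrarily large.*
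2. *There are simply connected symplectic $8$-manifolds with $\operatorname{Arn}<\operatorname{SM}=\operatorname{Mor}$. There are none of dimension $6$.*

**Theorem D.** *If $\omega$ has dense periods and $1\le N<n$, then some Hamiltonian diffeomorphism has exactly one fixed point.*

For $n\ge3$, Theorem D is contained in [16]. The new case is dimension four. It includes $\mathbb{CP}^2$ blown up at two points, and any closed symplectic four-manifold blown up at three points, with generic sizes.

We do not determine $\operatorname{Arn}$ in dimension four, for every form on a simply connected manifold, or for manifolds that are neither simply connected nor aspherical.

### Method

We cut a Morse function into pieces and turn each piece into a *plateau*, a region on which the Hamiltonian diffeomorphism is the identity. Ordinary Morse theory applies inside a plateau. We then use two operations that functions on $M$ do not allow.

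1. A full turn in a normal symplectic plane shifts all Morse indices in a plateau by two.
2. An isotropic disc can be added to a plateau without creating any other fixed point. Arcs join different plateaus, and $2$-discs correct their fundamental groups.

After these operations the $s$-cobordism theorem removes the superfluous fixed points.

Joining fixed points by arcs appears in the $C^0$ setting in Buhovsky–Humilière–Seyfaddini [6]. The smooth version, with actions and indices matched by spheres, appears in [16]. Laudenbach [18] studied the analogue of Theorem A for Lagrangian intersections in cotangent bundles. Our examples adapt those of Damian [8] and the mixed-prime torsion of [4, 20].

## 2. Blocks

A *block* is a compact manifold with corners $B$ whose boundary consists of a bottom $\partial_-B$, a top $\partial_+B$, and a side $\Sigma\times[-1,1]$ joining their boundaries. Any of these may be empty. We call $\Sigma=\Sigma\times\{0\}$ the *suture*. After rounding corners, a block is a compact manifold with a codimension zero submanifold $\partial_-B$ of its boundary. We identify blocks that are diffeomorphic in this sense.

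Handle decompositions of a block are relative to its bottom. By contrast, "$B$ is a $k$-handlebody" means that the underlying manifold is built from the empty set with handles of index at most $k$.

We say that $B$ is a *block for a function* $F$ defined near it if, for some $c$ and $\varepsilon>0$:

- $F$ maps $B$ into $[c-\varepsilon,c+\varepsilon]$, and $\partial_\pm B$ is the preimage of $c\pm\varepsilon$ in $B$;
- $F=c+\varepsilon t$ on the side, where $t\in[-1,1]$;
- $F$ has no critical point on $\partial B$.

If also $c=0$ and $0$ is the only critical value on $B$, we call $F$ *centred* on $B$. Then $B\cap\{|F|\le\varepsilon'\}$ is a copy of $B$ for every $0<\varepsilon'\le\varepsilon$.

We use four standard constructions.

**(B1) Replacement.** Suppose $F$ and $F'$ have diffeomorphic blocks. By uniqueness of collars we can replace $F$ inside its block by a copy of $F'$, composed with an increasing affine map, without changing $F$ near the boundary. In particular, any handle decomposition of the block can be realized in this way by a Morse function.

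**(B2) Flattening.** Let $B$ be a block for $F$ with $c=0$. Choose a collar coordinate $u$ across the side, with $u\le0$ on $B$, and a gradient-like field $\xi$ with $\xi u=0$ near the side. Put
$$\bar F=(1-\alpha(u))\,h(F)+\alpha(u)F .$$
Here $0\le\alpha\le1$ vanishes exactly for $u\le0$. The function $h$ vanishes on $[-\varepsilon,\varepsilon]$ and has positive derivative elsewhere. Choose $\alpha$ and $h$ so that $\bar F=F$ outside a small neighbourhood of $B$. In that neighbourhood,
$$\bar F=0\text{ on }B,\qquad \xi\bar F>0\text{ off }B,\qquad \xi F\ge0,\qquad \xi F>0\text{ off }\operatorname{int}B .$$
Near the suture, $\bar F=\alpha(u)F$. The function $\bar F$ is centred on a slightly larger copy of $B$. So every block admits a centred function.

**(B3) Products.** Let $Z$ be a block and $D$ a disc. Write $Z\times D$ for the block with bottom $\partial_-Z\times D$. Write $Z\times(D,\partial D)$ for the block with bottom $\partial_-Z\times D\cup Z\times\partial D$. A handle decomposition of $Z$ gives one of $Z\times(D,\partial D)$, with the same based complex and all indices raised by $\dim D$.

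Let $G$ be centred on $Z$, and put $r=|z|^2/2$ on $D$. For small $\rho$, the set $\{r\le\rho,\ |G\pm r|\le\rho/4\}$ is a block on which $G\pm r$ is centred. It is $Z\times D$ for the plus sign and $Z\times(D,\partial D)$ for the minus sign.

**(B4) Trivial handles.** A *trivial $k$-handle* is a copy of $D^k\times D^{d-1-k}\times[-1,1]$ attached to the side along a framed $(k-1)$-sphere in $\Sigma$. It adds a $k$-handle to every level. A handle decomposition of the old block gives one of the new block with the same handles.

### Cancellation

Complexes are finite, free and based over a group ring $R=\mathbb Z\pi$. A complex is *trivial* if it is a sum of copies of $\mathrm{id}\colon R\to R$. An isomorphism is *elementary* if in each degree it is a product of elementary matrices and diagonal matrices with entries in $\pm\pi$.

**Lemma 1.** *Let $B$ be a connected block of dimension $d\ge6$. Suppose that $\partial_\pm B$ are connected and that $\pi_1(\partial_\pm B)\to\pi_1B$ are isomorphisms. Suppose that $B$ has a handle decomposition with indices in $[2,d-2]$ whose complex over $\mathbb Z\pi_1B$ is elementarily isomorphic to $E\oplus T$, with $T$ trivial. Then $B$ has a handle decomposition with $\operatorname{rank}E$ handles.*

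*Proof.* Handle slides realize elementary changes of basis in degrees $2,\dots,d-2$ [17]. So we may assume that the complex is $E\oplus T$. Write $T=\bigoplus_k(X_{k+1}\to Y_k)$, and order the $k$-handles as $X_k,E_k,Y_k$.

Every intermediate level has fundamental group $\pi_1B$. Indeed, both parts into which it cuts $B$ do, and one of them is obtained from the level by attaching handles of index at least $3$. Thus the slab formed by $Y_k$ and $X_{k+1}$ is an $s$-cobordism with product side. By the $s$-cobordism theorem it is a product. ∎

Call a block $B\subset M$ *full* if $B$, $\partial_\pm B$ and $\Sigma$ are nonempty and connected, and $\pi_1\Sigma$ surjects onto the fundamental groups of $\partial_\pm B$, $B$ and $M$.

For a full block of dimension $d\ge6$, choose finitely many disjoint circles in $\Sigma$ that normally generate $\ker(\pi_1\Sigma\to\pi_1M)$. Attach trivial $2$-handles along them, with any framings. We call the result a *completion* of $B$. By van Kampen's theorem it satisfies the fundamental group hypothesis of Lemma 1, with group $\pi_1M$.

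### Two-level blocks

Consider a slab of a Morse function containing only critical points of index $k$ and, above them, of index $k+1$. Assume $k\ge2$ and $l=d-1-k\ge2$. In a middle level, make the attaching spheres $S^k$ transverse to the belt spheres $S^l$. Let $P$ be a regular neighbourhood of their union. The trajectories through $P$, together with the ascending and descending discs, form a block for the function.

By the normal form for transverse intersections, this block is a union of lower handles $D^k\times D^{l+1}$ and upper handles $D^{k+1}\times D^l$. For each intersection point we glue
$$D^k\times(\text{small disc in }S^l)\quad\text{to}\quad(\text{small disc in }S^k)\times D^l,$$
by a map that is the identity or a reflection on each factor. The bottom consists of the sets $S^{k-1}\times D^{l+1}$ and the unglued parts of the sets $S^k\times D^l$. Since $k,l\ge2$, the positions of the small discs do not matter. For a fixed gluing pattern, denote this block by $Q(k,l)$.

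**Lemma 2.**

(a) *$Q(k,l)$ is a $1$-handlebody, and*
$$Q(k,l)\times D^m=Q(k,l+m),\qquad Q(k,l)\times(D^m,\partial D^m)=Q(k+m,l).$$

(b) *Let $B\subset M$ be obtained from $Q(k,l)$ by attaching trivial $1$-handles. If $B$ is connected and $\pi_1B\to\pi_1M$ is onto, then $B$ is full.*

*Proof.* Part (a) is immediate from the description. For (b), the middle level $P$ of $B$ is a regular neighbourhood of the spheres and some arcs. The ascending and descending manifolds have codimension at least two in $B$ and in $\partial_\pm B$. Their complement in $B$ is $(P\setminus\text{spheres})\times[-1,1]$. Removing also the arcs from $P$ leaves $\Sigma\times[0,1)$. The claim follows by general position. ∎

## 3. Plateaus

Write $\phi_H$ for the time-one map of a function $H$, with the convention $\dot q=\partial_pH$, $\dot p=-\partial_qH$. We use Yorke's estimate [23] in the following form.

**(Y)** A $1$-periodic orbit of $H$ is constant if the first and second derivatives of $H$ are sufficiently small along it.

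**Definition.** A *plateau* of $\phi\in\operatorname{Ham}(M,\omega)$ is a triple $(W,g,F)$. Here $W\subset M$ is compact and is the closure of its interior, and $g,F$ are functions defined near $W$. We require:

- $g=0$ on $W$, and $\phi=\phi_g$ near $W$;
- some vector field $\xi$ near $W$ satisfies $\xi g>0$ off $W$ and $\xi F>0$ off $\operatorname{int}W$.

The plateau *carries* a block $B$ if $F$ has a block diffeomorphic to $B$ that lies in $\operatorname{int}W$ and contains all critical points of $F$.

The function $g$ vanishes to infinite order on $W$. So by (Y), $W$ is open and closed in $\operatorname{Fix}\phi$.

**Lemma 3.** *Let $F'$ equal $F$ outside a compact subset of $\operatorname{int}W$. For small $\lambda>0$ there is $\phi'\in\operatorname{Ham}(M,\omega)$ with*
$$\operatorname{Fix}\phi'=(\operatorname{Fix}\phi\setminus W)\cup\operatorname{Crit}F' .$$
*It equals $\phi$ near the first set and $\phi_{\lambda F'}$ near the second. Nondegenerate critical points of $F'$ give nondegenerate fixed points.*

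*Proof.* Extend $g$ to $M$. Take a cutoff $\chi$ equal to $1$ near $W$ and supported in a small neighbourhood of $W$. Put
$$g_\lambda=g+\lambda\chi F',\qquad \phi'=\phi_{g_\lambda}\phi_g^{-1}\phi .$$
Then $\phi'=\phi_{g_\lambda}$ near $W$, and $\phi'=\phi$ outside a small neighbourhood of $W$. As $\lambda\to0$, the fixed points of $\phi'$ in this neighbourhood converge to $W$. By (Y) they are therefore critical points of $g+\lambda F'$. Since $\xi(g+\lambda F')>0$ off $\operatorname{int}W$, these are exactly the critical points of $F'$. The last assertion follows by linearizing. ∎

By (B1), a plateau carrying $B$ can thus be traded for the critical points of any function with block $B$.

## 4. Attaching a handle to a plateau

Let $\operatorname{Fr}X$ denote the bundle of symplectic frames of $X$. We use the relative $h$-principle for isotropic immersions ([14, §3.4.2]; [10, §§14.1, 16.3]), combined with the isotropic neighbourhood theorem.

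**(H)** Let $\Delta$ be a compact ball in an isotropic subspace of $\mathbb R^{2n}$. Let $e$ be a germ along $\partial\Delta$ of a symplectic immersion of $\mathbb R^{2n}$ into a symplectic $2n$-manifold $X$. Suppose that $De\colon\partial\Delta\to\operatorname{Fr}X$ extends over $\Delta$. If $\dim\Delta=2$, suppose also that the extension projects to a disc of zero area. Then $e$ extends to a symplectic immersion of a neighbourhood of $\Delta$.

Let $1\le k\le\min(2,n-1)$. On $\mathbb R^{2n}$ use coordinates
$$(s,y,q,p,w)\in\mathbb R^k\times\mathbb R^k\times\mathbb R\times\mathbb R\times\mathbb C^{n-k-1},$$
with $y$ conjugate to $s$ and $p$ conjugate to $q$. Let $\delta=\{|s|\le1\}$ be the unit disc in the $s$-space, and let $S=\partial\delta$.

**Proposition 4.** *Let $(B,g,F)$ be a plateau of $\phi$, where $B$ is a block on which $F$ is centred. Put $M^\circ=M\setminus\operatorname{Fix}\phi$, and assume that $(M,M^\circ)$ is $3$-connected. Suppose a neighbourhood of $\delta$ is symplectically embedded in $M$ so that:*

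1. *$\delta\setminus S\subset M^\circ$. Near $S$ we have $B=\{|s|\ge1\}$, $F=p$ and $g=a(s)p$, where $a>0$ for $|s|<1$ and $a=0$ for $|s|\ge1$.*
2. *The coordinate frame along $\delta$ and its image under $D\phi$ are homotopic rel $S$ as maps $\delta\to\operatorname{Fr}M$. If $k=1$, the homotopy sweeps out zero area.*

*Then some $\phi'\in\operatorname{Ham}(M,\omega)$ has a plateau $W\supset B$ carrying $B$ with a trivial $k$-handle attached along $S$. Moreover $\operatorname{Fix}\phi'=\operatorname{Fix}\phi\cup W$, and $\phi'=\phi$ near $\operatorname{Fix}\phi\setminus B$. The same holds for finitely many disjoint discs at once.*

*Proof.* We write the proof for one disc. It applies verbatim to a disjoint union. General position is achieved by small Hamiltonian perturbations, which move distinct points independently in all directions. A small perturbation of $\phi$ supported in a compact subset of $M^\circ$ changes neither $\operatorname{Fix}\phi$ nor condition 2.

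Extend $a$ from a neighbourhood of $S$ to a function that is positive on the open disc. Take it so small that the isotropic set
$$\Delta=\{|s|\le1,\ 0\le q\le a(s),\ y=p=w=0\}$$
lies in the chart and $\Delta\setminus S\subset M^\circ$. The map $\phi_{ap}$ sends $(s,y,q,p,w)$ to $(s,\,y-p\,da,\,q+a,\,p,\,w)$. It carries $\delta$ to the top of $\Delta$ and agrees with $\phi$ near $S$. Since $2k<2n$, we may perturb $\phi$ so that $\phi(\delta)\cap\delta=S$.

**Step 1: an immersion.** There is a symplectic immersion $e$ of a neighbourhood of $\Delta$ into $M$ such that
$$e=\mathrm{id}\text{ near }\delta,\qquad e=\phi\,\phi_{ap}^{-1}\text{ near }\phi_{ap}(\delta),\qquad e(\Delta\setminus S)\subset M^\circ .$$
Indeed, the two prescriptions agree near $S$, and $\Delta$ minus a small neighbourhood of $S$ is a ball of dimension $k+1\le n$. Condition 2 supplies the extension required in (H). It can be pushed into $M^\circ$ because $(M,M^\circ)$ is $3$-connected.

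**Step 2: conjugation.** Choose $a_0$ with $0<a_0\le a$ on the open disc and $a_0=a$ near $S$. Take it so small that $e=\mathrm{id}$ near $\Delta_0=\Delta\cap\{q\le a_0(s)\}$. Put $a_t=(1-t)a_0+ta$ and $\delta_t=\phi_{a_tp}(\delta)$.

For $t$ near $0$ or $1$, the map $e$ is injective on $\delta_t$ and $e(\delta_t)\cap\delta=S$. Since $2k+1<2n$, we can make this true for all $t\in[0,1]$ by perturbing $e$ away from $\Delta_0\cup\delta_1$.

The functions $a_tp$ Poisson commute. Hence the germs $e\circ\phi_{a_tp}$ along $\delta$ are generated by the Hamiltonians $((a-a_0)p)\circ e^{-1}$, defined near $e(\delta_t)$. These vanish near $S$, so we can cut them off to have support in $M^\circ\setminus\delta$. We obtain a Hamiltonian isotopy $\theta_t$ of $M$ that is the identity near $\operatorname{Fix}\phi\cup\delta$ and satisfies $\theta_1\phi_{a_0p}=\phi$ near $\delta$.

Replace $\phi$ by its conjugate $\theta_1^{-1}\phi\,\theta_1$, and replace $a$ and $\Delta$ by $a_0$ and $\Delta_0$. The fixed set and the germ of $\phi$ along it are unchanged. Now
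$$\phi=\phi_{ap}\quad\text{on a small neighbourhood }U\text{ of }\delta .$$

**Step 3: general position.** For $x\in\Delta$, let $I_x$ be the segment of points of $\Delta$ with the same $s$-coordinate. We arrange that
$$\phi(x)\notin I_x\qquad\text{for all }x\in\Delta\setminus\delta. \tag{1}$$
This already holds in $U$, where $\phi(x)$ has $q$-coordinate greater than $a(s)$. The set $\Delta\setminus U$ is compact in $M^\circ\setminus\delta$. The pairs $(x,x')$ with $x'\in I_x$ depend on $k+2<2n$ parameters. So (1) holds after a small perturbation of $\phi$ near $\Delta\setminus U$. Shrink $U$ accordingly.

**Step 4: creating the handle.** Let $\chi(y,q,w)\in[0,1]$ be a bump function equal to $1$ exactly on a closed ball about the origin. Let $\zeta(p)$ be supported in $[-3\eta,3\eta]$, with
$$|\zeta|\le2\eta,\qquad \zeta(p)=p\text{ for }|p|\le\eta,\qquad \zeta'(p)<1\text{ for }|p|>\eta .$$
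Put
$$g'=a(s)\bigl(p-\chi\,\zeta(p)\bigr),\qquad \psi=\phi_{g'}\phi_{ap}^{-1}.$$
The map $\psi$ is Hamiltonian. It is supported in the set swept out by $\operatorname{supp}(g'-ap)$ under the flow of $ap$ for times in $[0,1]$.

Let $\operatorname{supp}\chi$ shrink to the origin, choosing $\eta$ so that $\eta\|d\chi\|_{C^0}\to0$. Then the support of $\psi$ eventually lies in any given neighbourhood of $\Delta$. The change of $s$ under $\psi$ tends uniformly to zero, because $\dot s=-a\zeta\,\partial_y\chi$ along the flow of $g'$. Regard $\psi$ as a map of $M$ and set $\phi'=\psi\phi$.

Let $x$ be a fixed point of $\phi'$. If $\phi(x)\notin\operatorname{supp}\psi$, then $x\in\operatorname{Fix}\phi$. Otherwise both $x$ and $\phi(x)$ lie in $\operatorname{supp}\psi$, and their $s$-coordinates are close. Any limit of such points is a point $x\in\Delta$ with $\phi(x)\in I_x$. By (1) it lies in $\delta$. Thus eventually all such points lie in $U$. Also, since $\Delta\cap\operatorname{Fix}\phi=S$, eventually $\phi'=\phi$ near $\operatorname{Fix}\phi\setminus U$.

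On $U$ we have $\phi'=\phi_{g'}$. Along the flow of $g'$,
$$\dot q=\partial_pg'=a(s)\bigl(1-\chi\zeta'(p)\bigr)\ge0 .$$
Equality holds exactly on $\{|s|\ge1\}$ and on the handle
$$\mathsf H=\{|s|\le1,\ \chi=1,\ |p|\le\eta\},$$
and $g'$ vanishes identically on these sets. Hence $\operatorname{Fix}\phi'=\operatorname{Fix}\phi\cup\mathsf H$.

Put $W=B\cup\mathsf H$. Near $\delta$ use the functions $g'$ and $p$ and the field $\partial_p$. Elsewhere near $B$ keep $g$, $F$ and $\xi$. Patch the two fields by a partition of unity in the region where $g'=g$. This makes $W$ a plateau. Since $F$ is centred on $B$, the set $W\cap\{|F|\le\eta/2\}$, with its side smoothed and pushed slightly inward, is the required block. ∎

## 5. The surgery theorem

Let $f$ be a Morse function on $M$. Let $K_1,\dots,K_v$ be disjoint connected blocks for $f$, and suppose that $m$ critical points lie outside them. Suppose each $K_i$ is a product of a block $Z_i$ with a disc $D=D^{2j_i}$, where $j_i\ge0$. Define a new block $B_i$ and a sign $\sigma_i$ by one of the rules
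$$K_i=Z_i\times D,\qquad B_i=Z_i\times(D,\partial D),\qquad\sigma_i=+1,$$
$$K_i=Z_i\times(D,\partial D),\qquad B_i=Z_i\times D,\qquad\sigma_i=-1 .$$
We call $\sigma_ij_i$ the *shift*. The blocks $B_i$ and $K_i$ have the same underlying manifold, so $B_i\subset M$.

Assume one of the following.

- Every $Z_i$ is a ball.
- We have $d\ge6$, and every $Z_i$ has dimension at least $4$ and is either a $1$-handlebody or a $2$-handlebody with $j_i\le1$.

If $d\ge6$, choose finitely many disjoint circles in the sutures of the $B_i$ that are null-homotopic in $M$. If $\omega$ has dense periods, choose also a forest on $\{1,\dots,v\}$. Each edge must join blocks $B_i$ with nonempty sutures and with shifts congruent modulo $N$.

**Theorem 5.** *There is a Hamiltonian diffeomorphism whose fixed set consists of $m$ nondegenerate points and a plateau. The plateau carries a block obtained from $\bigsqcup B_i$ by attaching a trivial $2$-handle along each chosen circle and a trivial $1$-handle along each edge.*

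*Proof.* **Step 1: symplectic products.** Choose $G_i$ centred on $Z_i$, with flattening $\bar G_i$. By (B1) and (B3), we can change $f$ inside $K_i$ so that its critical set there is $Z_i\times\{0\}$ and
$$f=\text{const}+\bar G_i(x)+\sigma_ir\quad\text{on }Z_i^+\times\{r\le\rho\}.$$
Here $Z_i^+$ is a neighbourhood of $Z_i$, and $r=|z|^2/2$ on $\mathbb C^{j_i}$. Positive constant factors are absorbed into $G_i$ and $z$.

We claim that this product can be made symplectic by moving $f$ by an isotopy and shrinking the neighbourhood. This is clear if $j_i=0$ or $Z_i$ is a ball.

Otherwise drop the index $i$. The normal frame of $Z^+$ is a section of a bundle with fibre the Stiefel manifold $V_{2j}(\mathbb R^d)$, which is $3$-connected. Since $Z$ has the homotopy type of a $2$-complex, this frame is homotopic to one of the form $(v_1,Jv_1,\dots,v_j,Jv_j)$, for a compatible almost complex structure $J$. So the tangent planes of $Z^+$ can be deformed to symplectic ones.

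Gromov's theorem on directed embeddings [10, Theorem 4.5.1] states that an embedded open manifold whose tangent planes can be deformed into an open subset of the Grassmann bundle is isotopic to one whose tangent planes lie in that subset. Thus we may assume that $Z^+$ is symplectic. Its symplectic normal bundle is trivial: either the base is homotopy equivalent to a graph, or the bundle is a smoothly trivial plane bundle. The claim now follows from the symplectic neighbourhood theorem. Indeed, tubular neighbourhoods are unique up to isotopy and orthogonal bundle maps, and such maps preserve $r$.

**Step 2: a full turn.** Let $H=\varepsilon f$ with $\varepsilon$ small. By (Y), the $1$-periodic orbits of $H$, and of $\varepsilon\bar G_i$ on $Z_i^+$, are constant. We may add to $H$ small multiples of bump functions equal to $1$ on the product neighbourhoods. This varies the values $c_i=H(Z_i)$ independently over an open set and creates no critical points. We fix these values in Step 4.

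Drop the index again and suppose $j>0$. Let $\chi(x)\in[0,1]$ be a cutoff, chosen before $\varepsilon$, equal to $1$ near $Z$ and compactly supported in the interior of $Z^+$. For $\eta\ll\varepsilon\rho$ there is a function $\kappa(r)$, compactly supported in $[0,\rho)$, with
$$\kappa(0)=0,\qquad \kappa'=2\pi-\varepsilon\text{ on }[0,\eta],\qquad -\varepsilon<\kappa'<2\pi-\varepsilon\text{ elsewhere}.$$
Replace $H$ by $H'=H+\sigma\chi(x)\kappa(r)$. A time-one orbit that meets the support of the new term stays in the product neighbourhood, because the speed is $O(\varepsilon)$ outside that support.

Along such an orbit $r$ is constant, and $z$ rotates with angular speed $\varepsilon+\chi\kappa'\in(0,2\pi]$. So a $1$-periodic orbit either has $z=0$, or has $r\le\eta$ and $\chi=1$ throughout. In both cases $x$ follows the flow of $\varepsilon\bar G$, and is therefore a constant point of $Z$. Thus the fixed set in this neighbourhood is
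$$W=Z\times\{r\le\eta\}.$$
Near $W$ we have $H'=c+2\pi\sigma r+g$, where
$$g=\varepsilon\bar G-\sigma b(r),\qquad b(r)=(2\pi-\varepsilon)r-\kappa(r).$$
Here $b=0$ on $[0,\eta]$ and $b'>0$ beyond. The flow of $2\pi r$ has period one and commutes with that of $g$. So $\phi_{H'}=\phi_g$ near $W$.

Put $F=G-\sigma r$ and $\xi=\xi_Z-\sigma\nabla r$, where $\xi_Z$ is the field from (B2). Then
$$\xi g=\varepsilon\,\xi_Z\bar G+2rb'(r)>0\text{ off }W,\qquad \xi F=\xi_ZG+2r>0\text{ off }\operatorname{int}W .$$
Hence $(W,g,F)$ is a plateau. The sign of $r$ has been reversed, so by (B3) this plateau carries $B_i$. For $j=0$ the same holds with $r=0$ and no modification of $H$.

From now on $W$ denotes the union of these plateaus. The function $F$ is centred on a copy of $B=\bigsqcup B_i$ in $\operatorname{int}W$.

**Step 3: charts.** For each edge choose a $0$-sphere consisting of one point in each of the two sutures. Let $S$ denote any of these $0$-spheres or of the chosen circles, all taken disjoint. We may move $B$, $F$ and $S$ by any isotopy supported in $\operatorname{int}W$.

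Replacing a short arc of a circle by a thin spiral changes the area of a spanning disc by any prescribed amount. So we may assume that each circle bounds a disc of zero area in $M$. Choose symplectic coordinates $(s,y,q,p,w)$ near each $S$ as in Section 4. For a circle, choose the trivialization of its symplectic normal bundle so that the coordinate frame extends over that disc.

Let $u$ be the collar coordinate in (B2). The pairs $(u,F)$ and $(1-|s|,p)$ define two normal $2$-coframes along $S$. They are homotopic, since the Stiefel manifold concerned is simply connected. By uniqueness of tubular neighbourhoods, after an isotopy supported near $S$ we have $u=1-|s|$ and $F=p$ near $S$.

Apply Lemma 3 with $F'=\bar F$. We get a map $\phi$ with $m$ nondegenerate fixed points and the plateau $(B,\lambda\bar F,F)$. Near $S$ we have $\lambda\bar F=\lambda\alpha(1-|s|)\,p$. Since $B$ is a $(d-4)$-handlebody, the pair $(M,M^\circ)$ is $3$-connected. By (H) and general position, the charts near the spheres extend to disjoint charts around discs $\delta$ with $\delta\setminus S\subset M^\circ$. This is condition 1 of Proposition 4.

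**Step 4: condition 2.** Join the identity to $\phi$ by the flow of $H'$, followed by the two flows used in Lemma 3. The Hamiltonians of these last two flows vanish to infinite order on $B$. So along $B_i$ this isotopy $\phi^t$ is, to first order, the loop $z\mapsto e^{-2\pi\sqrt{-1}\,\sigma_it}z$.

Suppose $\delta$ is a $2$-disc. Contracting $z$ to $0$ deforms the motion of $S$ to the stationary one. Hence $\phi|_\delta$ is homotopic to the inclusion rel $S$. Since $\pi_2\operatorname{Sp}(2n)=0$, the map $\pi_2\operatorname{Fr}M\to\pi_2M$ is injective. Condition 2 follows.

Suppose $\delta$ is an arc from $B_i$ to $B_{i'}$. The loop $\delta\cup\phi(\delta)$ bounds the strip $\phi^t(\delta)$, capped by the linear discs spanning the orbits of the endpoints. The area of this disc is the difference of the actions of the two capped orbits. The action is constant on each plateau of Step 2, and at $z=0$ it equals $c_i$. So the area is $\pm(c_i-c_{i'})$. The obstruction in $\pi_1\operatorname{Sp}(2n)=\mathbb Z$ to extending the frame over this disc is $\pm(\sigma_ij_i-\sigma_{i'}j_{i'})$. Both signs depend only on conventions.

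Adding a sphere $A$ to the disc changes these two numbers by $\omega(A)$ and $\pm c_1(A)$. The shifts are congruent modulo $N$. So both numbers can be made zero provided $c_i-c_{i'}$ lies in a certain coset of $\omega(\ker c_1)$, determined by the two shifts. These cosets are dense and the edges form a forest. We can therefore choose the $c_i$ in Step 2, one after another, so that this holds for every edge.

Proposition 4 completes the proof. ∎

## 6. Proofs of the main theorems

### Theorem A

Let $\pi=\pi_1M$, and let $C$ be the complex over $\mathbb Z\pi$ of an ordered Morse function on $M$. The Morse complex of a function computing $\operatorname{SM}(M)$ is, after a shift of degrees, simple homotopy equivalent to $C$ [8]. So it suffices to prove
$$\operatorname{Arn}(M,\omega)\le\operatorname{rank}E\quad\text{for every }E\text{ simple homotopy equivalent to }C. \tag{2}$$
The equality in the aspherical case then follows from [9].

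**Lemma 6.** *We may assume that $E$ lies in degrees $[0,d]$. There are then trivial complexes $T,T'$ in those degrees and an elementary isomorphism $C\oplus T\cong E\oplus T'$.*

*Proof.* Suppose the lowest degree $k$ of $E$ is negative. Then $\partial\colon E_{k+1}\to E_k$ has a section $s$. Delete $E_k$ from degree $k$ and put it in degree $k+2$ with differential $s$. This algebraic handle trading preserves the rank and the simple homotopy type. Repeat, and treat degrees above $d$ dually.

Let $C\to E$ be a simple equivalence. For $1\le k\le d$, add to $C$ the trivial complex $E_k\to E_k$ in degrees $k,k-1$, and map it to $E$ by $(\mathrm{id},\partial)$. The resulting equivalence is surjective. Its kernel is therefore contractible and splits off. The kernel is a sum of complexes $\mathrm{id}\colon P\to P$ with $P$ stably free. After adding more trivial complexes, we obtain an isomorphism $\Phi\colon C\oplus T\to E\oplus T'$ with $\sum(-1)^k[\Phi_k]=0$ in $\operatorname{Wh}(\pi)$.

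Now add trivial summands, acting on each by one matrix in both of its degrees, so as to make $[\Phi_0],\dots,[\Phi_{d-1}]$ vanish in turn. Then $[\Phi_d]=0$ as well. After a final stabilization $\Phi$ is elementary. ∎

Realize $T$ by creating cancelling pairs of handles in $M$. Realize $\Phi$ in degrees $2,\dots,d-2$ by handle slides. Write $T'=\bigoplus T'_k$ with $T'_k=(X_{k+1}\to Y_k)$. For $2\le k\le d-2$, order the $k$-handles as $X_k,E_k,Y_k$. We choose blocks as follows.

**The bottom block.** Let $K$ consist of all handles of index $0$ and $1$, together with the $2$-handles $X_2$ and $E_2$. It is a connected orientable $2$-handlebody, and $\pi_1K\to\pi$ is onto. Its complex over $\mathbb Z\pi$ is elementarily isomorphic to $E_{\le2}\oplus T'_0\oplus T'_1$.

We have $K=Z\times D^2$ for a $2$-handlebody $Z$ with the same complex. To see this, write the union of the $0$- and $1$-handles as $Z'\times D^2$. The attaching circles are homotopic, and hence isotopic, to disjoint circles in $\partial Z'\times\{0\}$. Their framings come from $\partial Z'$, because $\pi_1SO(d-4)\to\pi_1SO(d-2)$ is onto.

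Give $K$ the shift $+1$. The new block $Z\times(D^2,\partial D^2)$ has bottom $Z\times S^1$, top $\partial Z\times D^2$ and suture $\partial Z\times S^1$. As $\dim Z\ge4$, the manifold $\partial Z$ is connected and $\pi_1\partial Z\to\pi_1Z$ is onto. So this block is full. Its handles have indices $2,3,4$, and $4\le d-2$. By Lemma 1, its completions have handle decompositions with $\operatorname{rank}E_{\le2}$ handles.

**The top block.** Take all handles of index $d$ and $d-1$, together with $E_{d-2}$ and $Y_{d-2}$. The same argument upside down, with shift $-1$, leaves $\operatorname{rank}E_{\ge d-2}$ handles.

**The middle blocks.** For $2\le k\le d-3$ with $T'_k\ne0$, the handles $Y_k$ and $X_{k+1}$ form a two-level block. The level of $M$ between them is connected and has fundamental group $\pi$. Add trivial $1$-handles along arcs in that level to make the block connected and surjective on $\pi_1$. By Lemma 2 it is then a full $1$-handlebody. Give it shift $0$. Its complex is trivial, so by Lemma 1 its completions are products.

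The critical points outside these blocks correspond to $E_3,\dots,E_{d-3}$. Apply Theorem 5 with circles that complete all the blocks, and with no edges. No hypothesis on periods is needed. By Lemma 3 we obtain a Hamiltonian diffeomorphism with exactly $\operatorname{rank}E$ fixed points, all nondegenerate. This proves (2). ∎

### Theorem B

Let $t_k$ be the least number of generators of $\operatorname{Tors}H_k(M)$. It vanishes unless $2\le k\le d-3$. By Smale's theorem [22] there is a Morse function with $b_k+t_k+t_{k-1}$ critical points of index $k$.

After handle slides, its complex is the sum of $\operatorname{rank}H_*(M)$ copies of $\mathbb Z$ and of injections $X_{k+1}\to Y_k$ with cokernel $\operatorname{Tors}H_k(M)$. Order the handles so that $Y_k$ and $X_{k+1}$ are adjacent. Take as blocks the connected components of the resulting two-level blocks.

Consider such a component $Q(k,l)$. Let $k_0$ be the largest integer with $k_0\equiv k\pmod{2N}$ and $t_{k_0}\ne0$. Put $j=(k_0-k)/2\in N\mathbb Z$. Then $l-2j=d-1-k_0\ge2$, so Lemma 2 gives
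$$Q(k,l)=Q(k,l-2j)\times D^{2j}.$$
With shift $j$ this becomes the full block $Q(k_0,d-1-k_0)$.

Apply Theorem 5 with circles that complete each block, and with a tree joining all the blocks in each residue class $i\in\mathbb Z/2N$. For each class that occurs we obtain one block. It is connected and simply connected, and so are its top and bottom.

The complex of this block is a single square integer matrix in degrees $k_0+1$ and $k_0$, with cokernel $\bigoplus_{k\equiv i}\operatorname{Tors}H_k(M)$. Its Smith normal form has exactly $\tau_i$ diagonal entries different from $1$. By Lemma 1 the block has a handle decomposition with $2\tau_i$ handles. Lemma 3 now gives $\operatorname{Arn}\le\operatorname{BX}$, and [4] gives equality.

Finally let $b_2\ge3$. Both $c_1$ and $\operatorname{BX}$ are locally constant in $\omega$. Since $\ker c_1\subset\pi_2M$ has rank at least two, an arbitrarily small perturbation of $\omega$ gives two classes in $\ker c_1$ rationally independent areas. So the equality holds on a dense set.

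If a Hamiltonian has only nondegenerate fixed points for $\omega$, then for every nearby form it has the same number of fixed points, all nondegenerate. Together with [4], this shows that the set is open. ∎

### Theorem D

Take a Morse function, and a small ball block around each critical point. Give minima the shift $N$, maxima the shift $-N$, and all other points the shift $0$. Since $1\le N<n$, each $B_i$ is a single handle of index between $1$ and $d-1$. So its suture is nonempty.

Apply Theorem 5 with one tree joining all the blocks. The entire fixed set becomes a plateau carrying a block that is a ball $D^d$. Write its bottom as $\{b\le0\}\subset S^{d-1}$, where $0$ is a regular value of $b$. The smooth function $F(x)=e^{-1/|x|}\,b(x/|x|)$ has the origin as its only critical point. For small $\varepsilon$, the set $\{|x|\le1,\ |F|\le\varepsilon\}$ is a copy of this block. Now apply (B1) and Lemma 3. ∎

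## 7. Proof of Corollary C

**Part 1.** Fix $n\ge3$ and let $\Gamma=A_5^k$. As $k\to\infty$, the least number of generators of $\Gamma$ tends to infinity. The number of generators of its augmentation ideal stays bounded [7].

*The manifolds.* Let $X$ be a smooth projective surface with $\pi_1X=\Gamma$ [21], and let $A$ be an abelian variety of dimension $n+1$. Let $L$ and $\Lambda$ be very ample line bundles on them. Let $M'\subset X\times A$ be cut out by two general sections of $L^{n+1}\boxtimes\Lambda$.

Vanishing on a given curve imposes at least $n+2$ conditions on a section of $L^{n+1}$. Hence the pairs of sections of $L^{n+1}$ with infinitely many common zeros have codimension at least $n+2>\dim A$. So $M'\to A$ is finite, and $\Lambda$ is ample on $M'$.

Let $M\subset M'$ be a smooth divisor in the class $b\Lambda-K_{M'}$, with $b\gg0$. Then $K_M=b\Lambda|_M$. Take a Kähler form in the class $c_1(\Lambda|_M)$. Both $[\omega]$ and $c_1(M)$ are pulled back from a torus, so $M$ is symplectically aspherical. By the Lefschetz theorem, $\pi=\pi_1M=\Gamma\times\mathbb Z^{2n+2}$.

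*The count.* Let $R=\mathbb Z\pi$. Its augmentation ideal $I$ has $e$ generators, with $e$ independent of $k$. The ring $R$ is finite over the central subring $\mathbb Z[\mathbb Z^{2n+2}]$, so it has stable rank at most $s=2n+4$ [5]. This means that a unimodular column of length greater than $s$ can be shortened to a unimodular one by adding multiples of its last entry to the others. Such a column can also be reduced to $(1,0,\dots,0)$ by elementary operations.

Suppose a module has two generating sets $u_1,\dots,u_e$ and $x_1,\dots,x_c$, with $c\ge e+s$. We claim that elementary operations make $x_{e+1}=\dots=x_c=0$. Write $u_1=\sum b_ix_i$, and write $x_i\equiv a_iu_1$ modulo $u_2,\dots,u_e$. The column $(a_1,\dots,a_c,\,1-\sum b_ia_i)$ is unimodular, and its last entry annihilates $u_1$ in this quotient. So we may take $(a_i)$ unimodular, and then arrange $x_1\equiv u_1$. The quotient by $x_1$ has $e-1$ generators, and the claim follows by induction.

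Now take a Morse function with $\operatorname{Mor}(M)$ critical points. It has one minimum. So $\partial C_1=I$, and $c=\operatorname{rank}C_1$ is at least the number of generators of $\Gamma$.

If $c>e+s$, the claim makes $c-e$ basis vectors of $C_1$ into cycles. They are boundaries, so $\operatorname{rank}C_2\ge c-e>s$. For one such vector, its coefficients in the boundaries of the basis of $C_2$ form a unimodular column. Reduce this column to $(1,0,\dots,0)$ and cancel a pair of generators. We can repeat this until $c\le e+s$. By (2),
$$\operatorname{Mor}(M)-\operatorname{Arn}(M,\omega)\ge2(c-e-s)$$
for the original $c$. This tends to infinity with $k$.

**Part 2.** For simply connected manifolds of dimension at least six, the Morse inequalities and Smale's theorem give
$$\operatorname{SM}=\operatorname{Mor}=\operatorname{rank}H_*+2\sum t_k .$$
In dimension six only $t_2$ and $t_3$ can be nonzero. So $\operatorname{BX}=\operatorname{Mor}$, and hence $\operatorname{Arn}=\operatorname{Mor}$.

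For dimension eight, let $X$ be the Artin–Mumford threefold [3]. It is smooth, projective and unirational, hence simply connected [21], and $\operatorname{Tors}H_2(X)\ne0$. Put $Y=X\times\mathbb{CP}^1$. Choose a prime $\ell$ that does not divide the order of $\operatorname{Tors}H_*(Y)$. Choose a smooth projective surface $V$ with $\pi_1V=(\mathbb Z/\ell)^k$.

Compose a general projection $V\to\mathbb{CP}^4$ with a dominant rational map $\mathbb{CP}^4\dashrightarrow Y$. The pairs of distinct points identified by the latter map, on an open set where it has finite fibres, form a variety of dimension at most four. By general position under $\mathrm{PGL}_5$, the composition is birational onto its image.

Resolve this image by blowing up points and curves, which adds no torsion to the ambient homology. Then blow up its smooth strict transform $V'$, which has the same fundamental group as $V$. Call the result $M$.

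The manifold $M$ is simply connected and has $b_2\ge3$. An exceptional line over $V'$ shows that $N=1$. The blow-up formula gives
$$\operatorname{Tors}H_2(M)=\operatorname{Tors}H_2(Y),\qquad \operatorname{Tors}H_4(M)=\operatorname{Tors}H_4(Y)\oplus(\mathbb Z/\ell)^k .$$
For large $k$ we get $\tau_0=k<t_2+t_4$. So $\operatorname{BX}<\operatorname{SM}$, and Theorem B applies to symplectic forms arbitrarily close to a Kähler form. ∎
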